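# A positive proportion of cubic Dedekind zeta functions are negative at the central point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that $\zeta_K(1/2)<0$ for a positive proportion of cubic fields $K$, ordered by discriminant. We also prove the Lindelöf hypothesis in mean square over this family, in the discriminant aspect. For fields in which a given prime is inert, we obtain asymptotic formulas for the first two moments of $\zeta_K(1/2)$.

## 1. Introduction

For a cubic field, or more generally an étale cubic $\mathbb Q$-algebra $K$, put
$$D_K=|\mathrm{Disc}\,K|,\qquad L_K(z)=\zeta_K(\tfrac12+z)/\zeta(\tfrac12+z).$$
Bhargava, Taniguchi and Thorne [BTT] count cubic fields with local conditions, and one of their main applications is to the zeros of $L_K$ near $z=0$. They obtain the one-level density for Fourier support in $(-2/5,2/5)$. Even under GRH, this stops just short of giving a positive proportion of non-vanishing. It is expected that $\zeta_K(1/2)<0$ for every non-Galois cubic field.

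For quadratic fields, a positive proportion of non-vanishing is due to Soundararajan [S]. For cubic fields, the best previous results are these.

* Shankar, Södergren and Templier [SST] proved that $\zeta_K(1/2)<0$ for at least $X^{64/95-o(1)}$ of the $\asymp X$ cubic fields with $D_K\le X$. With one prime prescribed to be inert, they bounded the smoothed first moment by $O(X^{29/28})$. They left its asymptotic evaluation open.
* Ahlquist [A] proved that, under GRH, $\zeta_K(1/2)\ne0$ for at least 75% of cubic fields.

By a *family* we mean the set of cubic fields with a given sign of discriminant and given splitting types at finitely many primes, possibly none. All our results are unconditional.

**Theorem 1.** *For every family $\mathcal F$ there is $c>0$ with the following property. For each $\varepsilon>0$ and all large $X$, at least $cX$ non-Galois fields $K\in\mathcal F$ with $D_K\le X$ satisfy*
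$$\zeta_K(1/2)<-(\log X)^{1/2-\varepsilon}.$$

The constant $c$ given by the proof is small, and we do not compute it.

**Theorem 2.** *There is an absolute constant $C$ such that, for $X\ge2$ and $t\in\mathbb R$,*
$$\sum_{D_K\le X}|L_K(it)|^2\ll X(\log X)^4(1+|t|)^C.$$
*The sum is over all étale cubic algebras.*

**Theorem 3.** *Let $\mathcal F$ be a family in which some prime is prescribed to be inert. Let $W\in C_c^\infty(0,\infty)$ be nonnegative and nonzero. There are constants $\delta_0,c_1,c_3>0$ and $c_0,c_2$ such that*
$$\sum_{K\in\mathcal F}L_K(0)\,W(D_K/X)=c_1X\log X+c_0X+O(X^{1-\delta_0}),$$
$$\sum_{K\in\mathcal F}L_K(0)^2\,W(D_K/X)=c_3X\log^3X+c_2X\log^2X+O_\varepsilon\big(X(\log X)^{3/2+\varepsilon}\big).$$

### Method

In §2 we compose Shintani's functional equation with Ohno–Nakagawa reflection, in the form given by O'Dorney [O]. A related step, for the coefficients at primes, occurs in [A]. We then extend $L_K(z_1)L_K(z_2)$ to nonmaximal rings so that it is both positive definite and nearly self-dual. The extension is suggested by Yun's zeta functions of orders [Y].

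In §3 we prove a mean square bound with no logarithmic loss. Following the idea of Li [L], we inflate the family by positivity and apply the functional equation. A new difficulty is that reducible algebras produce poles on the dual side. We cancel them with a multiplier that becomes almost positive after a slow average over the size of the discriminant.

This does not give a mollified second moment, because the part of $L_K(0)$ of length $e^{-U}\sqrt{D_K}$ tolerates only a mollifier of length $e^{cU}$. In §5 we therefore mollify each part separately. Partial Euler products in this family drift upwards, so the poorly mollified parts are usually small. An amplifier controls the exceptional fields. Our mollifiers are truncated exponentials, as in Harper [H] and Radziwiłł–Soundararajan [RS].

### Conventions

We write $\langle z\rangle=1+|z|$. The letter $C$ denotes an absolute constant that may vary. The sum $\sum'_K$ runs over étale cubic algebras with weight $1/|\mathrm{Aut}\,K|$. There are $O(X)$ of these with $D_K\le X$.

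The function $(z-\frac12)^2L_K(z)$ is entire, and $L_K$ itself is entire if $K$ is a field. We use the convexity bound for $L_K$ freely. The function
$$\Xi_K(z)=D_K^{z/2}\gamma(z)L_K(z)$$
is even. Here $\gamma(0)=1$, and $\gamma$ is proportional to $\Gamma_{\mathbb R}(\frac12+z)^2$ or $\Gamma_{\mathbb R}(\frac12+z)\Gamma_{\mathbb R}(\frac32+z)$ according to the signature. Throughout,
$$s'=1-s,\qquad z'=z+2s-1.$$

## 2. A self-dual functional equation

### 2.1. Local sums

Cubic rings correspond to $\mathrm{GL}_2$-orbits of binary cubic forms. A *test function* at $p$ is an invariant function of a form modulo $p^2$. For a test function $\phi$, put
$$[\phi]=[\phi]_s(K)=\sum_{\mathcal O}\phi(\mathcal O)\,(\mathcal O_K\otimes\mathbb Z_p:\mathcal O)^{-2s},$$
where $\mathcal O$ runs over the orders of $K\otimes\mathbb Q_p$. Write $x=p^{-2s}$ and $\theta=p^{1-2s}$.

We use the following functions of the splitting type of a form modulo $p$.

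| | $(111)$ | $(21)$ | $(3)$ | $(1^21)$ | $(1^3)$ | $0$ |
|---|---|---|---|---|---|---|
| $\lambda$ | 2 | 0 | −1 | 1 | 0 | $p$ |
| $\chi$ | 1 | −1 | 1 | 0 | 0 | 0 |
| $\kappa$ | 0 | 0 | 0 | 1 | 1 | $p+1$ |
| $\rho$ | 0 | 0 | 0 | 0 | 1 | 1 |
| $\nu=1+\lambda-\kappa$ | 3 | 1 | 0 | 1 | 0 | 0 |

Thus $1+\lambda$ counts roots in $\mathbb P^1(\mathbb F_p)$, and $\nu$ counts simple roots. Evaluating these on the maximal order, we have
$$L_{K,p}(z)=1+\lambda a+\nu a^2+O(|a|^3),\qquad a=p^{-1/2-z}.$$
Let $\mathsf u,\mathsf r,\mathsf t,\mathbf 1_0$ be the indicators of the unramified types, of $(1^21)$, of $(1^3)$, and of $0$, respectively.

Let $o$ count overrings of index $p$. By [BST, Propositions 15–16], $o$ equals $0$ on maximal forms, $1$ on nonmaximal forms not divisible by $p$, and $1+\lambda(f)$ on $pf$. Subrings of index $p$ correspond to roots: the root $(1:0)$ of $(pa,b,c,d)$ gives the subring with form $(a,b,pc,p^2d)$. Double counting gives
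$$[\mathbf 1_0]=x^2[1],\qquad [o]=x[1+\lambda]=[1]-1+x^2[\lambda],\qquad [o\nu]=x[\nu].\tag{2.1}$$
The middle identity is the discriminant-reducing identity of [BST] and [BTT, §7].

Datskovsky and Wright [DW, Theorem 6.1] showed that, for every $p$,
$$[1]=\frac{\prod_{\mathfrak p\mid p}(1+x^{f_{\mathfrak p}})}{(1-x^2)(1-px^3)},\tag{2.2}$$
where the $f_{\mathfrak p}$ are the residue degrees. Put $\varpi=(1-x)(1-px^3)$. From (2.1), (2.2) and $\rho=\kappa-\lambda+\lambda\mathsf u$ we obtain
$$\begin{aligned}
\varpi[1]&=(1+x^2)\mathsf u+x\lambda\mathsf u+(1+x)\mathsf r+\mathsf t,\\
\varpi[\lambda]&=(x+px^2)\mathsf u+\lambda\mathsf u+(1+px^2)\mathsf r+px^2\mathsf t,\\
\varpi[\rho]&=(x^2+px^3)\mathsf u+px^4\lambda\mathsf u+(x+px^3)\mathsf r+\mathsf t,\\
[\chi]&=\chi,\qquad[\kappa]=(1+px^2)[1]-\mathsf u.
\end{aligned}\tag{2.3}$$
The right sides are evaluated at the splitting type of $K$.

Call $1,\lambda,\chi,\kappa,\rho$ the *basic functions*, and give them degrees $0,1,2,2,3$. By (2.3), a basic function satisfies $[\phi]_s(K)=\phi(\mathcal O_K)+O(|x|)$ for $\Re s\ge4/5$.

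### 2.2. Shintani zeta functions and reflection

Let $\phi=\prod_p\phi_p$ be a product of test functions, almost all equal to $1$. Its Shintani zeta functions are
$$\xi^\pm(s,\phi)=\sideset{}{'}\sum_{\pm\mathrm{Disc}\,K>0}D_K^{-s}\prod_p[\phi_p]_s(K).$$
We use the following known facts; see [BTT, §2.4].

**(S1)** The functions $(s-1)(s-\frac56)\xi^\pm(s,\phi)$ are entire of finite order. If $\phi$ has modulus $m$, the vector $\xi=(\xi^+,\xi^-)$ satisfies
$$\xi(1-s,\phi)=m^{4s}M(s)\,\xi(s,\hat\phi).$$
Here $\hat\phi=\prod\hat\phi_p$ is the finite Fourier transform, normalized by $m^{-4}$ and supported on forms whose middle coefficients are divisible by $3$. The matrix $M(s)$ is holomorphic for $\Re s>1/6$, with polynomial growth in vertical strips.

**(S2)** There are local linear functionals $\mathcal M_\beta$ for $\beta=1,0,\frac13$, called $\mathscr A,\mathscr B,\mathscr C$ in [BTT]. The residue at $s=1$ is a fixed linear combination of $\prod\mathcal M_1(\phi_p)$ and $\prod\mathcal M_0(\phi_p)$. The residue at $s=\frac56$ is a fixed multiple of $\prod\mathcal M_{1/3}(\phi_p)$. By [BTT, Theorem 2.4(iii)–(v)] and (2.1), the values of $\mathcal M_\beta$ on $1,\lambda,\chi,\kappa,\rho$ are
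$$1,\quad p^{-\beta},\quad0,\quad O(1/p),\quad O(1).$$

**(S3)** For $p\ge5$, Mori's formulas [TT, Theorem 11] give the following transforms modulo $p$:
$$\hat\lambda=p^{-1}\rho,\qquad\hat\rho=p^{-3}\lambda,\qquad\hat\kappa=p^{-2}\kappa,\qquad\hat\chi=p^{-2}\left(\tfrac{-3}p\right)\chi.$$

**Proposition 2.1.** *For $\Re s<0$,*
$$\xi^\pm(s,\phi)=\sideset{}{'}\sum_K\Gamma_K^\pm(s')D_K^{-s'}\prod_p[\phi_p]^\dagger(K).$$
*Here $\Gamma_K^\pm$ depends on $K$ only through its signature. For $4/5\le\Re s'\le4$ all factors are holomorphic, $\Gamma_K^\pm$ has polynomial growth, and $[\phi_p]^\dagger\ll p^C\sup|\phi_p|$. If $p\ge5$ and $\phi_p$ is basic, then*
$$[\phi_p]^\dagger=\theta^{\deg\phi_p}[\phi_p]_{s'}.\tag{2.4}$$

*Proof.* Let $M_d$ be $\mathbb Z/3$ twisted by the quadratic character of a square class $d$. Its Cartier dual is $M_{-3d}$. Cubic algebras of discriminant class $d$ correspond to $H^1(M_d)/\pm1$. Counting homomorphisms to $S_3$ shows that the weighted sum over these algebras is $(2|H^0(M_d)|)^{-1}\sum_{H^1(M_d)}$.

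For an even function $f_v$ on $H^1(\mathbb Q_v,M_d)$, use the Tate pairing to define
$$f_v^\vee(y)=|H^0(\mathbb Q_v,M_d)|^{-1}\sum_cf_v(c)\langle c,y\rangle.$$
Suppose almost every $f_v$ is the indicator of the unramified classes. Then
$$\frac1{|H^0(\mathbb Q,M_d)|}\sum_{H^1(\mathbb Q,M_d)}\prod_vf_v=\frac1{|H^0(\mathbb Q,M_{-3d})|}\sum_{H^1(\mathbb Q,M_{-3d})}\prod_vf_v^\vee.\tag{2.5}$$
For indicators of subgroups this is the Greenberg–Wiles formula [NSW, (8.7.9)]. Such indicators span the even functions on an $\mathbb F_3$-vector space, so (2.5) follows; see also [O].

For a function $F$ of cubic $\mathbb Q_p$-algebras, put $\mathcal R_sF=D_p^s(D_p^{-s}F)^\vee$, where $D_p$ is the local discriminant. We compute this for $p\ge5$.

If $d$ is ramified, then $H^0=H^1=0$, so $\mathsf r^\vee=\mathsf r$. If $d$ is unramified, then $\mathsf u$ is the indicator of the unramified classes, $\mathsf u+\mathsf t=1$, and $(1+\lambda)\mathsf u$ is $|H^0|$ times the indicator of $\{0\}$. So the transform fixes $\mathsf u$ and exchanges $\mathsf t$ with $\lambda\mathsf u$. Hence $\mathcal R_s$ fixes $\mathsf u$ and $\mathsf r$, and
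$$\mathcal R_s\mathsf t=x\lambda\mathsf u,\qquad\mathcal R_s(\lambda\mathsf u)=x^{-1}\mathsf t,\qquad\mathcal R_s\chi=\left(\tfrac{-3}p\right)\chi.$$
By (2.3), $\mathcal R_s$ fixes $[1]$ and $[\kappa]$, and satisfies $\mathcal R_s[\rho]=x[\lambda]$ and $\mathcal R_s[\lambda]=x^{-1}[\rho]$.

Apply (S1), and then apply (2.5) to $\xi(s',\hat\phi)$ for each $d$. To meet the hypothesis of (2.5), first replace $[1]$ by $\mathsf u+\mathsf r$ for $p>P$. Then let $P\to\infty$, using dominated convergence for $\Re s'>1$. This gives the formula with
$$[\phi_p]^\dagger=p^{4es'}\mathcal R_{s'}[\hat\phi_p]_{s'},$$
where $p^e$ is a modulus for $\phi_p$. Now (S3) gives (2.4). The general bound follows from $|\hat\phi_p|\le\sup|\phi_p|$, $|H^1|\le27$ and $D_p\le p^5$. ∎

### 2.3. A positive kernel

Put $a_i=p^{-1/2-z_i}$. Let $\Phi_2=\Phi_3=1$, and for $p\ge5$ define
$$\ell_p(a)=1+\lambda a+(\nu+po)a^2,\qquad\Phi_p=\ell_p(a_1)\ell_p(a_2)+po\,a_1a_2.$$
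Set
$$Z^\pm(s,z_1,z_2)=\sideset{}{'}\sum_{\pm\mathrm{Disc}\,K>0}D_K^{-s}\prod_p[\Phi_p]_s(K).$$

Expand this as a Dirichlet series in $z_1,z_2$. The $(n_1,n_2)$ coefficient is a Shintani zeta function whose test function has modulus and size at most $(n_1n_2)^C$. By (S1) and Phragmén–Lindelöf, there is therefore a $C_0$ such that $Z^\pm$ continues to $|\Re s|\le3$, $\Re z_i\ge C_0$. There it has polynomial growth, and its only poles are simple ones at $s=1,\frac56$.

**Proposition 2.2.** *Let $\Re z_i\ge C_0$.*

**(a)** *For $\Re s>1$,*
$$Z^\pm=\sideset{}{'}\sum_{\pm\mathrm{Disc}\,K>0}D_K^{-s}L_K(z_1)L_K(z_2)\,C_K.$$
*The product $C_K=\prod_p(1+O(p^{-6/5}))$ is holomorphic for $\Re s\ge\frac45$, $\Re z_i\ge-\frac1{10}$.*

**(b)** *For $-3\le\Re s<0$,*
$$Z^\pm=\sideset{}{'}\sum_K\Gamma_K^\pm(s')D_K^{-s'}\frac{L_K(z_1')L_K(z_2')}{\zeta(1+2z_1')\zeta(1+2z_2')}\,C_K^\dagger.$$
*The product $C_K^\dagger=\prod_p(1+O(p^{-6/5}))$ is holomorphic for $\frac45\le\Re s'\le4$, $\Re z_i'\ge-\frac1{10}$.*

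**(c)** *Each residue is a linear combination of functions*
$$\zeta(1+z_1+z_2)\,E_\beta(z_1,z_2)\prod_{i=1}^2\zeta(1+2z_i)\zeta(\tfrac12+\beta+z_i),$$
*with $\beta\in\{0,1\}$ at $s=1$ and $\beta=\frac13$ at $s=\frac56$. Each $E_\beta$ is bounded and holomorphic for $\Re z_i\ge-\frac1{10}$.*

*The bounds in (a) and (b) are uniform in $K$ and in the stated regions.*

*Proof.* The table gives
$$\lambda^2=\nu+\chi+p^2\mathbf 1_0,\qquad\lambda\nu=2\nu+\chi+\rho-1,\qquad\nu^2=2+3\lambda+\chi-4\kappa+2\rho+p\mathbf 1_0.$$
From (2.1) and the values of $o$,
$$[p^2\mathbf 1_0]=\theta^2[1],\qquad[po]=\theta[1+\lambda],\qquad[po\nu]=\theta[\nu],$$
$$[po\lambda]=\theta[\nu]+\theta^2[1+\lambda],\qquad[p^2o^2]=p\theta[1+\lambda]+\theta^2[\lambda+\lambda^2].$$
Consequently
$$\begin{aligned}[\Phi_p]={}&[1]+[\lambda](a_1+a_2)+\big([\nu]+\theta[1+\lambda]\big)(a_1^2+a_1a_2+a_2^2)\\&+\big([\chi]+\theta^2[1]\big)a_1a_2+p\theta[1+\lambda]a_1^2a_2^2+E.\end{aligned}\tag{2.6}$$
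Here $E$ is a sum of $O(1)$ terms $c\,\theta^j[\phi]a_1^ka_2^l$, where $c=O(1)$, $\phi$ is basic, $k+l\in\{3,4\}$, and $0\le j\le k+l-\deg\phi$.

In (a) we have $|a_i|\le p^{-2/5}$ and $|\theta|\le p^{-3/5}$. So (2.6) equals
$$1+\lambda(a_1+a_2)+\nu(a_1^2+a_2^2)+\lambda^2a_1a_2+O(p^{-6/5}),$$
as required.

For (b), apply Proposition 2.1 to (2.6) term by term. Put $a_i'=\theta a_i=p^{-1/2-z_i'}$. A term $\theta^j[\phi]a_1^ka_2^l$ becomes
$$\theta^{j+\deg\phi-k-l}\,[\phi]_{s'}\,(a_1')^k(a_2')^l.$$
Now $|\theta|\ge p^{3/5}$ and $|a_i'|\le p^{-2/5}$, so the dual factor is
$$1+\lambda(a_1'+a_2')+(\nu-1)\big((a_1')^2+(a_2')^2\big)+\lambda^2a_1'a_2'+O(p^{-6/5}).$$
This proves (b).

For (c), apply (S2) to (2.6), where now $|\theta|\le p^{-2/3}$. The local factor is
$$1+p^{-\beta}(a_1+a_2)+(1+p^{-\beta})(a_1^2+a_1a_2+a_2^2)+O(p^{-6/5}).$$
It agrees with the stated zeta factors up to $O(p^{-11/10})$. In all three parts, the primes $2$ and $3$ contribute bounded factors. ∎

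## 3. A mean square bound with no logarithmic loss

### 3.1. Set-up

Let $1\le\sigma\le2$, and put
$$g(z)=z(z-\tfrac12)^2,\qquad q_v(z)=1-\exp\big(\tfrac14(2v-\tfrac32-z)^2\big).$$
The zeros of $q_\sigma$ have real part $2\sigma-\frac32\pm2\sqrt{\pi n}$ with $n\ge0$. Hence $q_\sigma^{\pm1}$ is uniformly bounded for $|\Re z|\le\frac1{10}$.

Define $e_K$ by $\prod_{p\ge5}\ell_p(p^{-1/2-z})(\mathcal O_K)=e_K(z)L_K(z)$. On maximal orders, $\ell_p(a)$ has no zero with $|a|<3^{-1/2}$, and $5^{-2/5}<3^{-1/2}$. So $e_K^{\pm1}$ is holomorphic and uniformly bounded for $\Re z\ge-\frac1{10}$. Define
$$F_K(z)=g(z)q_\sigma(z)e_K(z)D_K^{z/2}L_K(z),$$
$$b_K(u,t)=\frac1{2\pi}\int F_K(i\tau)e^{-(\tau-t)^2-iu\tau}\,d\tau,$$
$$b_K^*(u,t)=\iint\langle u-u_1\rangle^{-2}e^{-|t-t_1|}|b_K(u_1,t_1)|\,du_1\,dt_1.$$
Thus $b_K(u,t)$ is a smoothed sum of coefficients of length about $e^{-u}\sqrt{D_K}$. Note that $b_K(u,-t)=\overline{b_K(u,t)}$.

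**Lemma 3.1.**

**(a)** *If $h^{(j)}(\tau)\ll e^{-|\tau-t|}$ for $0\le j\le2$, then*
$$\int h(\tau)F_K(i\tau)e^{-iu\tau}d\tau\ll b_K^*(u,t).$$
*If $h$ is holomorphic and $O(e^{-|\tau-t|})$ in $|\Im\tau|\le\frac1{10}$, the factor $\langle u-u_1\rangle^{-2}$ in $b_K^*$ may be replaced by $e^{-|u-u_1|/10}$.*

**(b)** *If $\partial_1^j\partial_2^kh\ll e^{-|\tau_1-t|-|\tau_2+t|}$ for $0\le j,k\le2$, then*
$$\iint h(\tau_1,\tau_2)F_K(i\tau_1)F_K(i\tau_2)e^{-iu(\tau_1+\tau_2)}d\tau_1d\tau_2\ll b_K^*(u,t)^2.$$

*Proof.* By Fourier inversion, the integral in (a) equals
$$\sqrt{2/\pi}\iint b_K(u_1,t_1)\left(\int h(\tau)e^{-(\tau-t_1)^2+i(u_1-u)\tau}d\tau\right)du_1\,dt_1.$$
Integrate the inner integral by parts twice, or shift its contour. For (b), do the same in each variable. ∎

For $X\ge1$, $0<\eta\le\frac1{100}$ and $A\ge4$, define
$$\omega(Y)=\frac{Y^{-\sigma}}{\cosh(\eta\log(Y/X))},$$
$$\mathcal K(u,t)=\sideset{}{'}\sum_K\omega(D_K)\int_{u-1}^u|b_K(u_1,t)|^2du_1,\qquad B=\sup_{u,t}\frac{\mathcal K(u,t)}{\langle t\rangle^{2A}}.$$
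By Cauchy–Schwarz,
$$\sideset{}{'}\sum_K\omega(D_K)b_K^*(u,t)^2\ll_A\langle t\rangle^{2A}B.\tag{3.1}$$
Also, for any $D>0$,
$$\int_0^\infty\omega(Y)\min_\pm(Y/D)^{\sigma\pm1/10}\,\frac{dY}Y\ll\omega(D).\tag{3.2}$$

**Proposition 3.2.** *There are absolute constants $A$ and $\eta$ for which $B\ll1$, uniformly in $X\ge1$ and $\sigma\in[1,2]$.*

### 3.2. Proof of Proposition 3.2

We assume $B<\infty$ until Step 5. Implied constants may depend on $A$, but not on $\eta$, $\sigma$ or $X$. Exponents $C$ do not depend on $A$.

Let $R\ge0$, $Y\ge1$ and $N=e^{-R}Y^{1/2}$. Put
$$v=s+\tfrac12(z_1+z_2)=s'+\tfrac12(z_1'+z_2').$$
For an entire multiplier $Q$, define
$$I_Q(Y)=\frac1{(2\pi i)^3}\iiint Y^sN^{z_1+z_2}e^{s^2+(z_1-it)^2+(z_2+it)^2}g(z_1)g(z_2)\,Q\cdot(Z^++Z^-)\,ds\,dz_1\,dz_2,$$
on the lines $\Re s=2$, $\Re z_i=C_0$. We use the three entire multipliers
$$Q_0=q_\sigma(z_1)q_\sigma(z_2),\qquad Q_1=q_v(z_1)q_v(z_2),\qquad Q_2=\frac{Q_1-Q_0}{v-\sigma}.$$
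The first is positive definite. The second cancels the dual poles, since
$$Q_1=\prod_{i=1}^2\Big(1-\exp\big(\tfrac14(z_i'-\tfrac12)^2\big)\Big).$$
Because $Y^sN^{z_1+z_2}=Y^ve^{-R(z_1+z_2)}$, we have
$$Y^{-\sigma}(I_{Q_1}-I_{Q_0})=Y\frac d{dY}\big(Y^{-\sigma}I_{Q_2}\big).\tag{3.3}$$

**Step 1: positivity.** For each ring $\mathcal O$, the product $\prod_p\Phi_p(\mathcal O)$ is a sum of terms $f(z_1)f(z_2)$, where $f$ is a Dirichlet series with real coefficients. Hence $I_{Q_0}(Y)$ is a sum of absolute squares, with positive weights proportional to $\exp(-\frac14\log^2(|\mathrm{Disc}\,\mathcal O|/Y))$.

Keep only the orders of $2$-power index, and the terms $f=\prod\ell_p$. By (2.2), $K$ has at least $2^j$ orders of index $2^{3j}$. Therefore
$$I_{Q_0}(Y)\gg\sideset{}{'}\sum_{D_K\le Y}(Y/D_K)^{1/6}\,\big|b_K\big(R-\tfrac12\log(Y/D_K),t\big)\big|^2.$$
If $R=u+\Delta$ with $\Delta\ge0$, it follows that
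$$\int_1^\infty\omega(Y)I_{Q_0}(Y)\frac{dY}Y\gg e^{-(2\sigma+2\eta-1/3)\Delta}\,\mathcal K(u,t).\tag{3.4}$$

**Step 2: the difference between $Q_0$ and $Q_1$.** When the real parts are bounded, $Q_0-1$ and $Q_1-1$ are both
$$\ll e^{2|\Im s|}\big(e^{-|\Im z_1|}+e^{-|\Im z_2|}\big).$$
By the maximum principle in $s$, so is $Q_2$.

Insert Proposition 2.2(a) into $I_{Q_2}$. For each $K$, move to $z_j=i\tau_j$ and $v=\sigma\pm\frac1{10}+ir$. No pole is crossed, because of $g$. The term of $K$ becomes
$$\iiint(Y/D_K)^v\,h_K\,F_K(i\tau_1)F_K(i\tau_2)e^{-iR(\tau_1+\tau_2)}\,d\tau_1\,d\tau_2\,dr.$$
The Gaussian factors and the bound for $Q_2$ give
$$h_K\ll e^{-|t|}e^{-|r|-|\tau_1-t|-|\tau_2+t|}.$$
By Cauchy's estimates, the same holds for the $\tau$-derivatives. Lemma 3.1(b), (3.1) and (3.2) now give
$$\int_1^\infty\omega(Y)|I_{Q_2}(Y)|\frac{dY}Y\ll e^{-|t|}\langle t\rangle^{2A}B\ll B.$$

The convexity bound on $\Re s=2$, $\Re z_i=0$ gives $I_{Q_2}(1)\ll\langle t\rangle^C$. The logarithmic derivative of $Y^\sigma\omega(Y)$ with respect to $\log Y$ is at most $\eta$ in size. Integrating (3.3) by parts therefore gives
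$$\int_1^\infty\omega(Y)(I_{Q_1}-I_{Q_0})\frac{dY}Y\ll\langle t\rangle^C+\eta B.\tag{3.5}$$
The boundary term at infinity vanishes along a sequence, by the integrability just proved. This suffices because $I_{Q_0}\ge0$ and $I_{Q_1}$ is bounded absolutely in Step 3.

**Step 3: the functional equation.** In $I_{Q_1}$, move $s$ to $\Re s=-1$.

For the residues, use Proposition 2.2(c) and move to $\Re z_i=\frac1{20}$. The factor $g$ cancels the poles at $z_i=0$ and $z_i=\frac12$. At $s=\frac56$ we cross simple poles at $z_i=\frac16$. Since $N\le Y^{1/2}$, the total there is
$$\ll\langle t\rangle^CY^{5/6}(1+N^{1/3})\ll\langle t\rangle^CY.$$
At $s=1$ the bound $\langle t\rangle^CY$ is immediate if $N\le1$. If $N>1$, it follows on moving $z_1$ to $\Re z_1=-\frac1{10}$, across the simple pole $z_1=-z_2$. After integration against $\omega(Y)\,dY/Y$, the residues contribute $O(\eta^{-1}\langle t\rangle^C)$.

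On $\Re s=-1$, insert Proposition 2.2(b). For each $K$, move to $z_j'=i\tau_j$ and then to $v=\sigma\pm\frac1{10}+ir$. No pole is crossed, because of $Q_1$. Since $z_1=2v-1-z_2'$ and $z_2=2v-1-z_1'$, the term of $K$ is
$$e^{2R}\iiint\Big(\frac Y{e^{4R}D_K}\Big)^v\,h_K^\dagger\,F_K(i\tau_1)F_K(i\tau_2)e^{iR(\tau_1+\tau_2)}\,d\tau_1\,d\tau_2\,dr.$$

The function $1/(\tau\zeta(1+2i\tau))$ is smooth, and it and its derivatives have polynomial growth. The other factors of $h_K^\dagger$ are holomorphic for $|\Re z_j'|\le\frac1{10}$. They have Gaussian decay in
$$\tfrac12(\tau_1+\tau_2)-r,\qquad2r-(\tau_2+t),\qquad2r-(\tau_1-t),$$
which are independent linear forms in $r$, $\tau_1-t$ and $\tau_2+t$. So $h_K^\dagger$ and its $\tau$-derivatives are
$$\ll\langle t\rangle^Ce^{-|r|-|\tau_1-t|-|\tau_2+t|}.$$
Apply Lemma 3.1(b), (3.1), (3.2) and the inequality $\omega(e^{4R}D)\le e^{-4(\sigma-\eta)R}\omega(D)$. We obtain
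$$\int_1^\infty\omega(Y)|I_{Q_1}(Y)|\frac{dY}Y\ll\langle t\rangle^C\Big(\eta^{-1}+e^{-(4\sigma-2-4\eta)R}\langle t\rangle^{2A}B\Big).\tag{3.6}$$

**Step 4: contraction.** Let $U\ge0$ and $u\ge-U$. Take $\Delta=28U$ and $R=u+\Delta\ge0$. We have
$$(2\sigma+2\eta-\tfrac13)-(4\sigma-2-4\eta)\le-\tfrac14,\qquad0<4\sigma-2-4\eta\le6.$$
So (3.4)–(3.6) give
$$\mathcal K(u,t)\ll\langle t\rangle^C\Big(e^{112U}(\eta^{-1}+\eta B)+e^{-U}\langle t\rangle^{2A}B\Big)\qquad(u\ge-U).\tag{3.7}$$

Now let $u<-U$. Since $\Xi_K$ is even, $F_K(-z)/F_K(z)$ is holomorphic and $O(\langle z\rangle)$ for $|\Re z|\le\frac1{10}$. The second part of Lemma 3.1(a) and Cauchy–Schwarz give
$$\mathcal K(u,t)\ll\langle t\rangle^2\iint e^{-|u+u_1|/10-|t+t_1|}\,\mathcal K(u_1,t_1)\,du_1\,dt_1.$$
For $u_1\ge-U$ use (3.7). For $u_1<-U$ we have $|u+u_1|>2U$, and we use the definition of $B$. Thus, for all $u,t$ and all $U\ge0$,
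$$\mathcal K(u,t)\le C_A\langle t\rangle^{C_1}\Big(e^{112U}(\eta^{-1}+\eta B)+e^{-U/5}\langle t\rangle^{2A}B\Big),$$
where $C_1\ge1$ is absolute and $C_A\ge1$ depends only on $A$.

Fix $A=281C_1$, and choose $U$ by $e^{U/5}=4C_A\langle t\rangle^{C_1}$. Then
$$B\le C'(\eta^{-1}+\eta B)+B/4$$
with $C'$ absolute. Fixing $\eta\le1/(4C')$ gives $B\ll1$.

**Step 5: finiteness.** For $\sigma=2$, the convexity bound gives $B<\infty$. Suppose the proposition holds for $\sigma_1$, and let $\max(1,\sigma_1-\eta/2)\le\sigma\le\sigma_1$. Lemma 3.1(a), with $h=e^{-(\tau-t)^2}q_\sigma(i\tau)/q_{\sigma_1}(i\tau)$, bounds $b_K$ for $\sigma$ by $b_K^*$ for $\sigma_1$. By (3.1) with $X=Y$,
$$\sideset{}{'}\sum_{Y\le D_K<2Y}|b_K(u,t)|^2\ll Y^{\sigma_1}\langle t\rangle^{2A}.$$
Since $\omega(Y)\ll_XY^{-\sigma-\eta}$, we get $B<\infty$ for $\sigma$, and Steps 1–4 apply. Finitely many repetitions reach $\sigma=1$. ∎

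### 3.3. Consequences, and proof of Theorem 2

Take $\sigma=1$ and sum (3.1) dyadically:
$$\sum_{D_K\le X}b_K^*(u,t)^2\ll X\langle t\rangle^{2A}.\tag{3.8}$$
In particular, if $h^{(j)}(\tau)\ll e^{-|\tau|}$ for $0\le j\le2$, then Lemma 3.1(a) gives
$$\sum_{D_K\le X}\Big|\int h(\tau)\,\tau\,D_K^{i\tau/2}L_K(i\tau)\,d\tau\Big|^2\ll X.\tag{3.9}$$

To prove Theorem 2, we may take $X$ large. For $|z-it|\le2/\log X$ we have
$$F_K(z)e^{(z-it)^2}=\int b_K(u,t)e^{uz}du.$$
Shifting contours gives $b_K(u,t)\ll D_K\langle t\rangle^Ce^{-|u|/10}$, so the range $|u|>40\log X$ is negligible. Since $b_K\ll b_K^*$, (3.8) gives
$$\sum_{D_K\le X}|zL_K(z)|^2\ll X(\log X)^2\langle t\rangle^C.$$
If $|t|>1/\log X$, take $z=it$. Otherwise average over the circle $|z-it|=2/\log X$. This proves Theorem 2. ∎

Phragmén–Lindelöf and partial summation now give, for $\Re z\ge0$ and $0<\epsilon\le1$,
$$\sideset{}{'}\sum_KD_K^{-1-\epsilon}\,\big|(z-\tfrac12)^2L_K(z)\big|^2\ll\epsilon^{-5}\langle z\rangle^C.\tag{3.10}$$

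## 4. Twisted moments

From now on $\mathcal F$ and $W$ are as in Theorem 3, and constants may depend on them. Let $c_{\mathcal F}X$ be the asymptotic number of $K\in\mathcal F$ with $D_K\le X$. Let $\widetilde W$ be the Mellin transform of $W$. Put
$$\mathbb E_X[T]=\frac1{c_{\mathcal F}\widetilde W(1)X}\sideset{}{'}\sum_{K\in\mathcal F}W(D_K/X)T(K),\qquad w(z)=\frac{\widetilde W(1+z/2)}{\widetilde W(1)}.$$

Let $\mathbf E$ denote expectation over independent random splitting types. At the primes defining $\mathcal F$, the type is the prescribed one. At other primes, the five types have probabilities proportional to $\frac16,\frac12,\frac13,\frac1p,\frac1{p^2}$. This is their limiting distribution in $\mathcal F$ [BTT, Theorem 1.3].

Write $L_p(z)$ for the random Euler factor and $L(z)=\prod_pL_p(z)$. Expectations involving $L(z)$ are defined by multiplying local expectations and continuing analytically. We have $\mathbf E\lambda=O(1/p)$, while $\mathbf E\nu$ and $\mathbf E\lambda^2$ are $1+O(1/p)$. So, for real parts at least $-\frac1{10}$,
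$$\begin{aligned}\mathbf EL_p(z)&=\zeta_p(1+2z)\big(1+O(p^{-6/5})\big),\\
\mathbf E[L_p(z_1)L_p(z_2)]&=\zeta_p(1+2z_1)\zeta_p(1+2z_2)\zeta_p(1+z_1+z_2)\big(1+O(p^{-6/5})\big).\end{aligned}\tag{4.1}$$

Call $\psi=\prod_{p\mid m}\psi_p$ *elementary of level $m$* if each $\psi_p$ is a function of the splitting type at $p$ with $|\psi_p|\le1$. For a function $T$ of finitely many splitting types, put
$$\|T\|_*=\inf\Big\{\sum_j|c_j|m_j:\ T=\sum_jc_j\psi_j,\ \psi_j\text{ elementary of level }m_j\Big\}.$$
This norm is submultiplicative.

**Proposition 4.1.** *There is an absolute $\delta\in(0,\frac1{100})$ with the following property. Let $X$ be large, $n\in\{0,1,2\}$, $\Re z_i=\delta+3/\log X$, and $\Sigma=\sum_{i\le n}z_i$. Then*
$$\begin{aligned}\mathbb E_X\Big[T\prod_{i\le n}\Xi_K(z_i)\Big]={}&w(\Sigma)X^{\Sigma/2}\,\mathbf E\Big[T\prod_{i\le n}\gamma(z_i)L(z_i)\Big]\\&+O\Big(\|T\|_*X^{-\delta(1-n/2)}(\log X)^5\prod_{i\le n}e^{-|\Im z_i|}\Big).\end{aligned}$$

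*Proof.* We may take $T=\psi$ elementary of level $m$. Enlarging $m$ by a bounded factor, assume that $6\mid m$ and that $\psi$ includes the splitting conditions defining $\mathcal F$. Then $\psi$ vanishes on algebras that are not fields. If $n<2$, set the missing $a_i$ equal to $0$ in §2.3.

Let $\Phi_p^{\max}$ be the test function equal to $\prod_iL_p(z_i)$ on maximal rings and to $0$ on the others. For squarefree $q$ prime to $m$, define $Z_q$ like $Z^\pm$, with two changes: use $\psi_p\Phi_p^{\max}$ at $p\mid m$, and $\Phi_p^{\max}-\Phi_p$ at $p\mid q$. In the region of absolute convergence,
$$Z_\psi:=\sideset{}{'}\sum_{K\in\mathcal F}\psi(K)D_K^{-s}\prod_iL_K(z_i)=\sum_qZ_q.$$

Put $\epsilon=1/\log X$ and, for a large integer $C_2$,
$$G_q=\frac{(s-1)(s-\frac56)\prod_i(z_i-\frac12)^2(z_i'-\frac12)^2}{\big((s+10)\prod_i(z_i+10)\big)^{C_2}}\,Z_q.$$
Inside $|\Re s|<3$, this function is holomorphic on three tubes.

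1. On $\Re s>1+\epsilon$, $\Re z_i>0$, it is $O(\epsilon^{-5}q^{-11/10})$, by Proposition 2.2(a) and (3.10).
2. On $\Re s<-\epsilon$, $\Re z_i'>0$, it is $O(\epsilon^{-5}(qm)^C)$. This follows from Proposition 2.2(b) and (3.10), using the general bound of Proposition 2.1 at $p\mid qm$.
3. On $\Re z_i>C_0$, it is $O((qm)^C)$, as in §2.3.

The union of these tubes is connected. By Bochner's tube theorem, $G_q$ extends to its convex hull; compare [DGH]. The extension omits every value $c$ that $G_q$ omits, since $1/(G_q-c)$ also extends. So it is $O(\epsilon^{-5}(qm)^C)$.

Suppose that $1-\delta\le\Re s\le1+2\epsilon$ and $\Re z_i\ge\delta+3\epsilon$. The complex line $\zeta\mapsto(s-\zeta,(z_i+\zeta)_i)$ lies in the first tube when its first coordinate has real part $1+2\epsilon$. It lies in the second when that real part is $-2\epsilon$. The three lines theorem gives, for some $0\le\vartheta\le3\delta$,
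$$G_q\ll\epsilon^{-5}q^{-11(1-\vartheta)/10}(qm)^{C\vartheta}\ll\epsilon^{-5}m\,q^{-21/20},$$
provided $\delta$ is small enough.

We may therefore sum over $q$. This continues $Z_\psi$ meromorphically to $\Re s\ge1-\delta$, $\Re z_i\ge\delta+3\epsilon$. When $\Re z_i=\delta+3\epsilon$ and $1-\delta\le\Re s\le2$, the function $(s-1)Z_\psi$ is holomorphic and is
$$\ll m\epsilon^{-5}\Big(\langle s\rangle\prod_i\langle z_i\rangle\Big)^C.$$

For $\Re z_i>\frac12$ the Euler products converge uniformly in $K$. So the residue at $s=1$ is $c_{\mathcal F}\mathbf E[\psi\prod L(z_i)]$ there, and hence throughout by continuation. Finally, integrate $\widetilde W(s+\Sigma/2)X^{s+\Sigma/2}Z_\psi$ over $\Re s=2$ and move to $\Re s=1-\delta$. The factors $\gamma(z_i)$ supply the exponential decay. ∎

### Shortened central values

Fix a real $h\in C_c^\infty(1,2)$ with $\int h=1$ and $\int uh(u)\,du=\int u^2h(u)\,du=0$. Put $H(z)=\int h(u)e^{-uz}du$. Then $H(z)=1+O(z^3)$ near $0$, and $H$ decays rapidly in vertical strips. Also $H(z)\ll\max(e^{-\Re z},e^{-2\Re z})$. Define the real numbers
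$$\mathcal L_U(K)=\frac1{\pi i}\int_{(1)}\Xi_K(z)H(Uz)\frac{dz}z.$$
Since $\Xi_K$ is even, $\mathcal L_0=L_K(0)$, and
$$\mathcal L_0-\mathcal L_U=\frac1{2\pi i}\int_{(0)}\Xi_K(z)\frac{H(-Uz)-H(Uz)}z\,dz.$$
The kernel vanishes at $z=0$, so (3.9) applies. It gives
$$\mathbb E_X[(\mathcal L_0-\mathcal L_U)^2]\ll U^8\qquad(U\ge1).\tag{4.2}$$

Put $\mathcal H_T(z)=\mathbf E[TL(z)]/\zeta(1+2z)$. By (4.1), this is holomorphic and $O(\|T\|_*)$ for $\Re z\ge-\frac1{10}$. Apply Proposition 4.1 with $n=1$, and move the main term to $\Re z=-\frac1{10}$. For $0\le U\le\frac1{10}\log X$ we obtain
$$\mathbb E_X[T\mathcal L_U]=\mathcal H_T(0)\big(\tfrac12\log X+c'\big)+\mathcal H_T'(0)+O(\|T\|_*X^{-\delta/3}),\tag{4.3}$$
where $c'$ is a constant.

Next let $\mathcal L$ be $\mathcal L_U$ or $\mathcal L_U-\mathcal L_{2U}$. Correspondingly, let $\Psi(z)$ be $H(Uz)/z$ or $(H(Uz)-H(2Uz))/z$. The case $n=2$ gives
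$$\begin{aligned}\mathbb E_X[T\mathcal L^2]={}&\frac1{(\pi i)^2}\iint w(z_1+z_2)X^{(z_1+z_2)/2}\,\mathbf E[TL(z_1)L(z_2)]\prod_i\gamma(z_i)\Psi(z_i)\,dz_i\\&+O\big(\|T\|_*e^{-2\delta U}(\log X)^5\big),\end{aligned}\tag{4.4}$$
with contours in $\Re z_i>0$.

*Proof of Theorem 3.* There are $O(X^{1/2})$ cyclic cubic fields with $D_K\ll X$. By Burgess's bound they contribute $O(X^{7/8+\varepsilon})$ to either moment, so the weights in $\sum'$ do not matter.

The first formula is (4.3) with $T=1$ and $U=0$. Its leading constant is positive because every $L_p(0)$ is positive.

For the second, use (4.4) with $T=1$, $\mathcal L=\mathcal L_U$ and $U=(\log\log X)^2$. Put $\Re z_2=1/U$ and move $z_1$ to $\Re z_1=-2/U$. By (4.1), the pole $z_1=-z_2$ and the new integral contribute $O(U^3)$.

In the residue at $z_1=0$, move $z_2$ to $\Re z_2=-1/U$. The new integral is $o(1)$. Up to $O(U^3)$, the residue at $z_2=0$ is a fixed cubic polynomial in $\log X$. Its leading coefficient is
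$$\frac1{24}\prod_p(1-1/p)^3\,\mathbf E[L_p(0)^2]>0.$$
By (4.2) and Cauchy–Schwarz, replacing $\mathcal L_U$ by $\mathcal L_0$ costs $O(U^4(\log X)^{3/2})$. ∎

## 5. Proof of Theorem 1

Passing to a subfamily, we may assume that some prime is inert in $\mathcal F$. Take $W$ supported in $[\frac12,1]$, and assume $\varepsilon<\frac12$. The norms $\|\cdot\|_2$ and $\|\cdot\|_4$ refer to $\mathbf E$.

### 5.1. Mollifiers

Let $y$ be large and let $I$ be a set of primes up to $y$. Put $P_I(z)=\prod_{p\in I}L_p(z)$ and $P_I=P_I(0)>0$. For $i\ge0$ define the *block sums*
$$S_i=\sum_{\substack{p\in I\\y^{2^{-i-1}}<p\le y^{2^{-i}}}}\log L_p(0).$$
Let $E_n(x)=\sum_{j\le n}x^j/j!$, which is positive for even $n$. For an integer $k\ge3$, put
$$P_{I,k}^\pm=\prod_{i\ge0}E_{2(k+i)}(\pm S_i)>0.$$

**Lemma 5.1.** *The following hold uniformly in $I$, $y$ and $k$.*

**(a)** $\|P_{I,k}^\pm\|_*\le y^{32k}$.

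**(b)** *If $|S_i|\le(k+i)/5$ for all $i$, then $\frac12\le P_{I,k}^-P_I\le2$.*

**(c)** $\|P_{I,k}^-P_I-1\|_4\ll e^{-k}$ *and* $\|P_{I,k}^+-P_I\|_2\ll e^{-k}\|P_I\|_2$.

**(d)** *For $|\Re z|\le2/\log y$, we have $\|P_I(z)/P_I\|_4\ll\langle z\log y\rangle^C$. For $|z|\le1/\log y$, we have $\|P_I(z)\|_2^2\asymp\prod_{p\in I}(1+3/p)$.*

*Proof.* Since $|\log L_p(0)|\le3$, we have $1+\|S_i\|_*\le y^{4\cdot2^{-i}}$. Submultiplicativity gives (a).

Taylor's theorem gives $|E_n(x)e^{-x}-1|\le e^{5|x|-n}$. Hence
$$P_{I,k}^\pm P_I^{\mp1}=\prod_i(1+r_i),\qquad|r_i|\le e^{5|S_i|-2(k+i)},$$
where $r_i$ depends only on the $i$th block. This gives (b).

For fixed real $\beta$ we have $\mathbf E[L_p(0)^\beta]=1+O_\beta(1/p)$, so $\mathbf Ee^{\beta S_i}\asymp_\beta1$. The blocks are independent, both under $\mathbf E$ and under the measure tilted by $P_I^2/\mathbf E[P_I^2]$. Under either measure, $r_i$ has $L^4$ norm $O(e^{-k-i})$. Expanding the product proves (c).

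For (d), note that $\mathbf E|L_p(z)/L_p(0)|^4=1+O(|p^{-z}-1|/p)$ and
$$\sum_{p\le y}\frac{|p^{-z}-1|}p\ll1+\log\langle z\log y\rangle.\tag{5.1}$$
This gives the first assertion. The second follows from (4.1) with $z_1=z$ and $z_2=\bar z$. ∎

**Lemma 5.2.** *Let $M=P_{I,k}^-$, where $I$ consists of all primes up to $y$. Suppose that $(\log X)^{1/20}\le U\le\frac1{10}\log X$ and $64k\log y\le\delta U$. Then, uniformly,*
$$\mathbb E_X[M^2\mathcal L_U^2]\ll\Big(\frac{\log X}{\log y}\Big)^3,\qquad\mathbb E_X[M^2(\mathcal L_U-\mathcal L_{2U})^2]\ll\Big(\frac U{\log y}\Big)^3.$$

*Proof.* Use (4.4) with $T=M^2$. Its error term is $o(1)$ by Lemma 5.1(a). By Lemma 5.1(c), (d) and Hölder's inequality, $\|MP_I(z)\|_2\ll\langle z\log y\rangle^C$. Combining this with (4.1), (5.1) and Mertens' theorem gives
$$\mathbf E[M^2L(z_1)L(z_2)]=\zeta(1+2z_1)\zeta(1+2z_2)\zeta(1+z_1+z_2)\,\mathcal G(z_1,z_2).$$
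Here $\mathcal G$ is holomorphic, and for $|\Re z_i|\le2/\log y$ it satisfies
$$\mathcal G\ll(\log y)^{-3}\langle z_1\log y\rangle^C\langle z_2\log y\rangle^C.$$
Since $\log y\le U$, the decay of $H(Uz)$ absorbs the last two factors.

For the first bound, take $\Re z_i=1/\log X$ and use
$$\iint|z_1z_2|^{-2}|z_1+z_2|^{-1}\,|dz_1\,dz_2|\ll(\log X)^3.$$

For the second, $\Psi(z)\zeta(1+2z)$ is holomorphic for $|\Re z|\le2/U$. There it is $O_j(U^2\langle Uz\rangle^{-j})$ for every $j$. Put $\Re z_2=1/U$ and move $z_1$ to $\Re z_1=-2/U$. The only pole is $z_1=-z_2$. Both its residue and the new integral are $O(U^3/(\log y)^3)$. ∎

### 5.2. Parameters and the amplified first moment

Fix $k_*$ so large that Lemma 5.1(c) gives $\|P_{I,k_*}^+-P_I\|_2\le\frac12\|P_I\|_2$. We shall choose, in this order, a small $\delta_*>0$, a large integer $k$, and a small $\alpha>0$. Then $X\to\infty$. Implied constants are independent of $k$ and $\alpha$ unless indicated.

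Put $U_j=2^{-j}\alpha\log X$, and let $J$ be the largest index with $U_J\ge(\log X)^{1/20}$. For $0\le j\le J$, define $y_j$ by
$$\log y_j=\frac{\delta U_j}{64(k+j)}.$$
Let $P_j$ be the Euler product over $p\le y_j$. Let $M_j$ be its mollifier $P^-$, with parameters $y_j$ and $k+j$.

Put $y_*=X^{\delta_*}$, and let $I$ be the set of primes in $(y_0,y_*]$. Define the amplifier $\Pi=P_{I,k_*}^+$, with blocks determined by $y_*$. Finally, put
$$\Lambda=\frac{\log X}{\log y_0}=\frac{64k}{\delta\alpha}.$$
For small $\delta_*$ and $\alpha$, both $\|\Pi\|_*$ and $\|M_0\|_*$ are at most $X^{\delta/20}$. Also $\|P_I\|_2^2\asymp(\delta_*\Lambda)^3$.

Take $T=M_0\Pi$ in (4.3). By independence and (4.1),
$$\mathcal H_T(z)=\mathbf E[M_0P_0(z)]\;\mathbf E[\Pi P_I(z)]\prod_{p\le y_*}(1-p^{-1-2z})\prod_{p>y_*}\big(1+O(p^{-6/5})\big).$$
By Lemma 5.1, this is $O(\|P_I\|_2^2/\log y_*)$ for $|z|\le1/\log y_*$.

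At $z=0$, the first expectation is $1+O(e^{-k})$ and the second is at least $\frac12\|P_I\|_2^2$. So $\mathcal H_T(0)\gg\|P_I\|_2^2/\log y_*$ for large $k$. Cauchy's estimate now gives
$$\mathcal H_T'(0)\ll\delta_*\mathcal H_T(0)\log X,$$
with a constant independent of $\delta_*$. Fix $\delta_*$ small enough. Then (4.3) gives
$$\mathbb E_X[\mathcal L_{U_0}M_0\Pi]\ge c_*\Lambda^3,\tag{5.2}$$
where $c_*>0$ is independent of $k$ and $\alpha$.

Proposition 4.1 with $n=0$ also gives
$$\mathbb E_X[\Pi^2]\ll\Lambda^3,\qquad\mathbb E_X[\Pi^4]\ll_\Lambda1.\tag{5.3}$$
For the second bound, note that $E_n(x)\le e^{|x|}$ and that $\Pi$ has $O(\log\Lambda)$ nonempty blocks.

### 5.3. The good set

Let $G$ be the set of fields satisfying the following three conditions.

1. For each $0\le j\le J$, the block sums $S_{j,i}$ of $M_j$ satisfy $|S_{j,i}|\le(k+j+i)/5$.
2. For each $1\le j\le J$, we have $P_0/P_j\ge e^{j/4-k}$.
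3. We have $P_0\ge(\log X)^{1/2-\varepsilon/2}$.

The upward drift of the Euler products comes from
$$\mathbf E\log L_p(0)=\frac1{2p}+O(p^{-3/2}),\qquad\log L_p(0)\ll p^{-1/2}.$$
Since $\frac12\log2>\frac13$, the mean of $\log(P_0/P_j)$ is at least $j/3-O(1)$. Its deviation $\Delta_j$ from the mean satisfies $\mathbf E\Delta_j^4\ll j^2$. Likewise, $\log P_0$ has mean $\frac12\log\log X+O_\Lambda(1)$, and its deviation $\Delta_\infty$ satisfies $\mathbf E\Delta_\infty^4\ll(\log\log X)^2$.

So, for large $k$ and $X$,
$$\mathbf 1_{G^c}\le\mathcal B:=\sum_{j,i}\Big(\frac{5S_{j,i}}{k+j+i}\Big)^4+\sum_{j=1}^J\Big(\frac{12\Delta_j}{k+j}\Big)^4+\Big(\frac{4\Delta_\infty}{\varepsilon\log\log X}\Big)^4.$$
Since $\mathbf ES_{j,i}^4\ll1$, we have $\mathbf E\mathcal B\ll1/k+o(1)$.

Moreover $\|\mathcal B\|_*\ll y_0^9$. The function $\mathcal B$ involves only primes up to $y_0$, so in the random model it is independent of $\Pi$. Proposition 4.1 with $n=0$ gives
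$$\mathbb E_X[\Pi^2\mathbf 1_{G^c}]\le\mathbf E[\Pi^2]\,\mathbf E[\mathcal B]+o(1)\ll\Lambda^3/k.$$
By Lemma 5.2, $\mathbb E_X[M_0^2\mathcal L_{U_0}^2]\ll\Lambda^3$. Cauchy–Schwarz therefore gives
$$\mathbb E_X\big[|\mathcal L_{U_0}|M_0\Pi\mathbf 1_{G^c}\big]\ll\Lambda^3k^{-1/2}.\tag{5.4}$$

### 5.4. Conclusion

On $G$, Lemma 5.1(b) gives $\frac12\le M_jP_j\le2$ for every $j$. Hence, on $G$,
$$M_0\le4e^{k-j/4}M_j,\qquad M_0\le2(\log X)^{-1/4}.$$
Write
$$\mathcal L_0-\mathcal L_{U_0}=\sum_{j=1}^J(\mathcal L_{U_j}-\mathcal L_{2U_j})+(\mathcal L_0-\mathcal L_{U_J}).$$
Apply Lemma 5.2 with the mollifier $M_j$ to the $j$th term, and (4.2) to the last term. Minkowski's inequality gives
$$\mathbb E_X\big[(\mathcal L_0-\mathcal L_{U_0})^2M_0^2\mathbf 1_G\big]^{1/2}\ll\sum_{j\ge1}e^{k-j/4}(k+j)^{3/2}+\frac{U_J^4}{(\log X)^{1/4}}\ll e^{2k}.\tag{5.5}$$
This bound is independent of $\alpha$.

Let $G'=\{K\in G:L_K(0)M_0\ge1\}$. On $G\setminus G'$ we have $L_K(0)M_0\Pi\le\Pi$, and $\mathbb E_X[\Pi]\ll\Lambda^{3/2}$. Combining (5.2)–(5.5), we get
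$$\mathbb E_X[L_K(0)M_0\Pi\mathbf 1_{G'}]\ge c_*\Lambda^3-O\big(\Lambda^3k^{-1/2}+e^{2k}\Lambda^{3/2}\big).$$
Fix $k$ large. Then fix $\alpha$ so small that the right side is at least $\frac12c_*\Lambda^3$. These choices do not depend on $\varepsilon$.

By Hölder's inequality, the left side is at most
$$\mathbb E_X[L_K(0)^2M_0^2\mathbf 1_G]^{1/2}\;\mathbb E_X[\Pi^4]^{1/4}\;\mathbb E_X[\mathbf 1_{G'}]^{1/4}.$$
The first two factors are bounded as $X\to\infty$, by Lemma 5.2, (5.5) and (5.3). Hence $\mathbb E_X[\mathbf 1_{G'}]\gg1$. So $G'$ contains $\gg X$ fields with $D_K\le X$, of which only $O(X^{1/2})$ are Galois.

Every $K\in G'$ satisfies
$$L_K(0)\ge1/M_0\ge P_0/2\ge\tfrac12(\log X)^{1/2-\varepsilon/2}.$$
Since $\zeta_K(1/2)=\zeta(1/2)L_K(0)$ and $\zeta(1/2)<0$, Theorem 1 follows. ∎
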